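\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\HH{\mathbb H^3}
\newcommand\E{\mathbb E}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Dim{Dim}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\vol{vol}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}[section]

\begin{document}

\title[Carleman inequalities and the density of states]{Carleman inequalities and continuity of the density of states on hyperbolic 3-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the integrated density of states of $-\Delta+V$ on $\HH$ is continuous for every stationary random potential $V$ with a finite eighth moment. No independence or regularity of the law is assumed. The main tool is a Carleman inequality whose weight is a holomorphic representation of $SL_2(\C)$. As an application, we bound eigenvalue multiplicities on large closed hyperbolic $3$-manifolds, uniformly over bounded sets of potentials.
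\end{abstract}
\maketitle

\section{Introduction}

This paper settles the continuity problem for the integrated density of states on the hyperbolic space $\HH$ by means of the weighted inequality
\begin{equation}\label{e-carl}
\|u\|_{m,\infty}^2\le C\,\frac{\log(m+2)}{m+1}\Bigl(\|u\|_{m,2}^2+\|(\Delta+1)u\|_{m,2}^2\Bigr).
\end{equation}
To explain the notation, write $\HH=G/SU(2)$ with $G=SL_2(\C)$, and let $o$ be the base point. Let $\rho_m$ be the $m$-th symmetric power of the standard representation of $G$. It acts on $F_m=\C^{m+1}$, which carries an $SU(2)$-invariant Hermitian norm. We set
\[
|\xi|_x=|\rho_m(g)^{-1}\xi|,\qquad x=go,\quad \xi\in F_m.
\]
For $u\colon\HH\to F_m$, the $L^p$ norm of $x\mapsto|u(x)|_x$ is denoted by $\|u\|_{m,p}$. The Laplacian $\Delta\le0$ acts on each component. The matrix $\rho_m(g)^{-1}$ takes the place of the exponential weight in Euclidean Carleman inequalities such as those of \cite{KRS}.

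Let $G$ act on a standard probability space $\Omega$, preserving the measure. A \textit{stationary potential} is a jointly measurable real function $V_\omega(x)$ such that $V_{g\omega}(gx)=V_\omega(x)$. When $H_\omega=-\Delta+V_\omega$ is essentially self-adjoint on $C_0^\infty(\HH)$, for instance when $V$ is bounded, its \textit{density of states} is the measure
\[
\nu(I)=|D|^{-1}\,\E\tr\bigl(1_D\,1_I(H_\omega)\,1_D\bigr).
\]
By stationarity, $\nu$ is the same for all bounded sets $D$ of volume $|D|>0$. The integrated density of states is the distribution function of $\nu$, so the question is whether $\nu$ can have atoms.

On $\Z^n$ it cannot, by a theorem of W.~Craig and B.~Simon \cite{CS}. The question for $\R^n$ is one of the problems in Simon's list \cite{Simon}. J.~Bourgain and A.~Klein \cite{BK} answered it for $n\le3$ by proving log-H\"older continuity for all bounded potentials. Wegner estimates give continuity in every dimension, and also on amenable coverings, but they require a regular law; see \cite{CHK,LPPV}.

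These results rely on approximation by large domains with negligible boundary, and hyperbolic space has no such domains. For operators on non-amenable graphs there are other methods; see \cite{BSV} and the recent papers \cite{Bor,Nach}. We know of no counterpart of the Bourgain--Klein theorem on a hyperbolic space. Atoms do occur for closely related operators, such as the Hodge Laplacian in the middle degree on $\mathbb H^{2n}$.

\subsection{Main results}

The symbol $\lesssim$ stands for an inequality up to an absolute constant.

\begin{Thm}\label{T-carl}
There is an absolute constant $C$ such that \eqref{e-carl} holds for all $m\ge0$ and all $u\in C_0^\infty(\HH,F_m)$.
\end{Thm}

\begin{Thm}\label{T-dos}
Let $V$ be a stationary potential on $\HH$ with $\E|V(o)|^8<\infty$, and let $E\in\R$. Almost surely, the equation $-\Delta u+V_\omega u=Eu$ has no nonzero distributional solution in $L^2(\HH)$. In particular, the density of states has no atoms.
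\end{Thm}

For bounded potentials the continuity is uniform in the law.

\begin{Cor}\label{C-unif}
For all $M,\eta>0$ there is $\epsilon>0$ such that $\nu([E,E+\epsilon])\le\eta$ for every $|E|\le M$ and every stationary potential with $|V|\le M$.
\end{Cor}

\begin{Rem}
Theorem \ref{T-dos} covers stationary Gaussian fields, Poisson potentials with bounded compactly supported bumps of either sign, and bounded potentials with arbitrary correlations. Unlike \cite{BK}, we do not obtain an explicit modulus of continuity. We make no claim about dimensions $n\ge4$.
\end{Rem}

\begin{Rem}\label{R-plan}
The proof of Theorem \ref{T-dos} is a non-commutative form of the complex quasimomentum method of L.~Thomas \cite{Th}. We let $d(\rho_m)$ be the von Neumann dimension of the space of solutions with $\|u\|_{m,2}<\infty$, and show that for odd $m$
\[
(m+1)\,d(\rho_0)\le d(\rho_m)\le C_{V,E}\log(m+2).
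\]
The upper bound comes from \eqref{e-carl}. The representations $\rho_m$, with $m\to\infty$, were used by W.~M\"uller \cite{Mu} to study analytic torsion.

The lower bound is related to a question of W.~L\"uck \cite{Lu}: does twisting by a representation multiply $L^2$-Betti numbers by its dimension? For finite matrices over a group ring, this was proved in \cite{KS} for locally indicable groups and in \cite{BJ} for sofic groups. Those results do not cover differential operators with random coefficients. We prove the inequality that we need by deforming representations of a right-angled reflection group. The construction is akin to bending \cite{JM}; see also \cite{GT} for deformations of representations in $L^2$-cohomology.
\end{Rem}

\subsection{Eigenvalues on closed manifolds}

Theorem \ref{T-dos} has a consequence in which there is no randomness. We say that closed orientable hyperbolic $3$-manifolds $X_j$ \textit{converge to} $\HH$ if two conditions hold. Their injectivity radii have a positive lower bound, and for each $R$ the points of injectivity radius less than $R$ occupy a proportion of $X_j$ that tends to $0$. This is the uniformly discrete Benjamini--Schramm convergence of \cite{A7}.

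\begin{Thm}\label{T-mult}
Let $X_j$ converge to $\HH$, and let $V_j$ be real functions on $X_j$ with $\sup_j\|V_j\|_\infty<\infty$. Let $I_j$ be intervals in a fixed bounded set, with $|I_j|\to0$. Then the number of eigenvalues of $-\Delta+V_j$ in $I_j$, counted with multiplicity, is $o(\vol X_j)$.
\end{Thm}

For $V_j=0$ this follows from \cite{A7}, because the limiting spectral measure is explicit. Here the potentials $V_j$ need not be related to one another.

\section{Proof of Theorem \ref{T-carl}}

\subsection{Preliminary results}

Normalize the Haar measure so that $\int_G\psi(go)\,dg=\int_{\HH}\psi$. For $Y\in\mathfrak{sl}_2(\C)$ let
\[
\bar\partial_Y\phi(g)=\frac{\partial}{\partial\bar\zeta}\,\phi(g\exp\zeta Y)\Big|_{\zeta=0}.
\]
Let $Y_0=\operatorname{diag}(1,-1)$, and let $Y_+$, $Y_-$ be the upper and lower elementary nilpotent matrices. The antiholomorphic Casimir operator is
\[
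\mathcal C=\bar\partial_{Y_0}^2-2\bar\partial_{Y_0}+4\bar\partial_{Y_+}\bar\partial_{Y_-}.
\]
It is bi-invariant and equal to its own transpose. It commutes with multiplication by holomorphic functions.

On functions of $go$, the operator $\mathcal C$ coincides with $\Delta$. Indeed, it induces an invariant operator of order at most two on $\HH$ that kills constants, and so a multiple of $\Delta$. If $y$ is the height in the upper half-space model, both operators send $y^s$ to $s(s-2)y^s$.

For $j\in\Z$ and $v\in\R$, let $T_{j,v}$ be the unitary principal series representation of $G$. It acts on functions on $\C^2\setminus\{0\}$ that are homogeneous of bidegree $\bigl(-1+\frac{iv+j}2,\,-1+\frac{iv-j}2\bigr)$. In $T_{j,v}$, the operator $\mathcal C+1$ is multiplication by $(iv-j)^2/4$. The restriction of $T_{j,v}$ to $SU(2)$ contains $\rho_m$ at most once, and does not contain it if $|j|>m$. We need the Plancherel theorem of Gelfand and Naimark \cite[Theorem 11.2]{Kn}.

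\begin{Thm}\label{T-planch}
There is $c_0>0$ such that, for $\phi\in C_0^\infty(G)$ and $T_{j,v}(\phi)=\int_G\phi(g)T_{j,v}(g)\,dg$,
\begin{align*}
\phi(1)&=c_0\sum_{j\in\Z}\int_\R\tr T_{j,v}(\phi)\,(j^2+v^2)\,dv,\\
\|\phi\|_2^2&=c_0\sum_{j\in\Z}\int_\R\|T_{j,v}(\phi)\|_{HS}^2\,(j^2+v^2)\,dv.
\end{align*}
\end{Thm}

\subsection{Proof of Theorem \ref{T-carl}}

The norms in \eqref{e-carl} are invariant under $u\mapsto\rho_m(g)^{-1}u(g\,\cdot)$, so it suffices to estimate $|u(o)|$.

\smallbreak
\underline{Step 1.} Let $f(g)=\rho_m(g)^{-1}u(go)$. Since $\rho_m$ is holomorphic,
\[
(\mathcal C+1)f(g)=\rho_m(g)^{-1}\bigl((\Delta+1)u\bigr)(go).
\]
Fix a unit vector $\xi\in F_m$ and let $\phi=\la f,\xi\ra$. For $k\in SU(2)$ we have $\phi(gk)=\la f(g),\rho_m(k)\xi\ra$, and similarly for $(\mathcal C+1)\phi$. The restriction of $\rho_m$ to $SU(2)$ is irreducible, so Schur's orthogonality relations give
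\begin{equation}\label{e-schur}
\|\phi\|_2^2=\frac{\|u\|_{m,2}^2}{m+1},\qquad
\|(\mathcal C+1)\phi\|_2^2=\frac{\|(\Delta+1)u\|_{m,2}^2}{m+1}.
\end{equation}

\smallbreak
\underline{Step 2.} Write
\[
T_{j,v}(\phi)=\int_GT_{j,v}(g)\int_{SU(2)}\la f(g),\rho_m(k)\xi\ra\,T_{j,v}(k)\,dk\,dg.
\]
By the same relations, the inner integral kills every $SU(2)$-type other than $\rho_m$. In the copy of $\rho_m$, it kills the vectors orthogonal to $\xi$. Hence $T_{j,v}(\phi)$ has rank at most one, and it vanishes for $|j|>m$. In particular, $|\tr T_{j,v}(\phi)|\le\|T_{j,v}(\phi)\|_{HS}$.

Theorem \ref{T-planch} and the Cauchy--Schwarz inequality now give
\[
|\phi(1)|^2\le c_0\sum_{|j|\le m}\int_\R\frac{(j^2+v^2)\,dv}{1+\frac1{16}(j^2+v^2)^2}\;
\bigl(\|\phi\|_2^2+\|(\mathcal C+1)\phi\|_2^2\bigr).
\]
The $j$-th integral is $\lesssim(1+|j|)^{-1}$, so the sum is $\lesssim\log(m+2)$. Taking $\xi$ parallel to $u(o)$ and using \eqref{e-schur}, we obtain \eqref{e-carl}. \qed

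\subsection{A corollary and a local estimate}

\begin{Cor}\label{C-ext}
Inequality \eqref{e-carl} holds for every $u\in H^2_{\mathrm{loc}}(\HH,F_m)$ for which its right-hand side is finite.
\end{Cor}

\begin{proof}
By density, it holds for compactly supported $H^2$ functions. The norms $|\cdot|_x$ and $|\cdot|_y$ are comparable when $\dist(x,y)\le2$, with constants that depend only on $m$. Interior elliptic estimates therefore give $\|\nabla u\|_{m,2}<\infty$. Apply \eqref{e-carl} to $\chi_Ru$, where $\chi_R$ is a cutoff equal to $1$ on $B(o,R)$, with uniformly bounded gradient and Laplacian, and let $R\to\infty$.
\end{proof}

The function $(4\pi\sinh s)^{-1}$ of the distance $s$ is a fundamental solution of $-\Delta-1$. Fix a smooth $\chi$ supported in $[0,1)$ and equal to $1$ near $0$. For $0<r\le1$ put $q_r(s)=\chi(s/r)/(4\pi\sinh s)$. Then $(-\Delta-1)q_r=\delta-b_r$, where $b_r$ is smooth, supported in $s\le r$, and $|b_r|\lesssim r^{-3}$. We write $*$ for integration against these radial kernels.

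\begin{Lemma}\label{L-loc}
Let $u,U\in L^2_{\mathrm{loc}}(\HH)$ satisfy $(\Delta+1)u=Uu$ in the sense of distributions. Then
\begin{equation}\label{e-param}
u=b_r*u-q_r*(Uu).
\end{equation}
Moreover, $u\in H^2_{\mathrm{loc}}$ and
\begin{equation}\label{e-loc}
|u(x)|\lesssim\bigl(1+\|U\|_{L^2(B(x,1))}\bigr)^3\,\|u\|_{L^2(B(x,1))}.
\end{equation}
\end{Lemma}

\begin{proof}
Testing the equation with $q_r*\psi$, $\psi\in C_0^\infty$, gives \eqref{e-param}. Take $r=\frac15(1+\|U\|_{L^2(B(x,1))})^{-2}$. We have $\|q_r\|_{8/3}\lesssim r^{1/8}$ and $\|b_r\|_{8/7}\lesssim r^{-3/8}$. By the inequalities of H\"older and Young,
\[
\|u\|_{L^{p_1}(B(x,s-r))}\lesssim r^{-3/8}\|u\|_{L^p(B(x,s))},\qquad \tfrac1{p_1}=\tfrac1p-\tfrac18,
\]
for $2\le p\le8$ and $r<s\le1$. Four applications give \eqref{e-loc}. Thus $Uu\in L^2_{\mathrm{loc}}$, and so $u\in H^2_{\mathrm{loc}}$.
\end{proof}

\section{Continuity of the density of states}

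In this section $V$ and $E$ are as in Theorem \ref{T-dos}, and $U=V-E+1$. A \textit{solution} is a locally square integrable function, possibly vector valued, with $(\Delta+1)u=U_\omega u$ in the sense of distributions.

We begin by fixing an auxiliary lattice. Let $G^\pm$ be the group of maps $v\mapsto gv$ and $v\mapsto g\bar v$ of $\C^2$, with $g\in G$. It maps onto the full isometry group of $\HH$, with kernel $\{\pm1\}$. By Poincar\'e's theorem, the reflections $r_1,\dots,r_{12}$ in the faces of a right-angled dodecahedron generate a discrete cocompact group; see \cite[Chapter 7]{Ra}. Its defining relations are $r_i^2=1$, and $r_ir_j=r_jr_i$ when the faces are adjacent. We write $i\sim j$ for adjacency.

Let $W\subset G^\pm$ be the preimage of this group, and choose lifts $s_i$ of $r_i$. A pair of reflections in orthogonal planes lifts, up to signs and conjugation, to $v\mapsto\bar v$ and $v\mapsto\operatorname{diag}(i,-i)\bar v$. Hence
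\begin{equation}\label{e-rel}
s_i^2=1,\qquad s_is_j=-s_js_i\quad(i\sim j).
\end{equation}
Together with the statement that $-1$ is central of order two, these relations present $W$, since they present $W/\{\pm1\}$. So the representations of $W$ that send $-1$ to $-I$ are the modules over the complex algebra $\mathcal A$ with generators $s_i$ and relations \eqref{e-rel}.

By Selberg's lemma, $W\cap G$ has a torsion-free subgroup $\Lambda$ of finite index. It acts freely and cocompactly on $\HH$. Let $D$ be a bounded Borel fundamental domain. All representations and modules below are finite dimensional.

\subsection{Weighted spaces of solutions}

A \textit{covariant operator} is a measurable, uniformly bounded family $T_\omega\colon L^2(\HH,F)\to L^2(\HH,F')$ such that $T_{\lambda\omega}$ is the translate of $T_\omega$ by $\lambda$, for all $\lambda\in\Lambda$. Here $F$ and $F'$ are finite-dimensional Hilbert spaces. The formula
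\[
\Tr T=\E\tr(1_DT_\omega1_D)
\]
defines a faithful normal trace; see \cite{At,LPV}. We call $T$ \textit{square summable} if $\Tr T^*T<\infty$. Such operators form a two-sided ideal.

If $N=(N_\omega)$ is a family of closed subspaces whose orthogonal projections form a covariant operator $P$, we put $\Dim N=\Tr P$. For any covariant $T$, the polar decomposition of $TP$ gives
\begin{equation}\label{e-rank}
\Dim N=\Dim(N\cap\ker T)+\Dim\overline{TN}.
\end{equation}

Let $\pi$ be a representation of $\Lambda$ on $F$, not necessarily unitary. Define the weight $w_\pi(x)=\pi(\lambda)$ for $x\in\lambda D$, and set
\[
N_\omega(\pi)=\{h\in L^2(\HH,F)\colon w_\pi h\text{ is a solution}\}.
\]

\begin{Lemma}\label{L-ker}
There are a finite set $S\subset\Lambda$ and square summable covariant operators $K_s\colon L^2(\HH)\to L^2(\HH,\C^2)$, $s\in S$, such that for every $\pi$
\[
N(\pi)=\ker A^\pi,\qquad A^\pi=\iota\otimes I+\sum_{s\in S}K_s\otimes\pi(s),
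\]
where $\iota h=(h,0)$.
\end{Lemma}

\begin{proof}
Let $K'u=q_1*(Uu)-b_1*u$. Solutions satisfy $u+K'u=0$, by \eqref{e-param}. Let $D'$ be a bounded open neighborhood of $\overline D$. Choose a $C^2$-dense sequence $(\psi_j)$ in $C_0^\infty(D')$, an orthonormal sequence $(e_j)$ in $L^2(D)$, and numbers $\epsilon_j>0$ with $\sum\epsilon_j^2\|\psi_j\|_{C^2}^2<\infty$. Put
\[
K''u=\sum_{\lambda\in\Lambda}\sum_j\epsilon_j\Bigl(\int u\,(\Delta+1-U)(\psi_j\circ\lambda^{-1})\Bigr)\,e_j\circ\lambda^{-1}.
\]
Then $K''u=0$ exactly when $u$ is a solution. With $K=(K',K'')$, the solutions therefore form the kernel of $\iota+K$ in $L^2_{\mathrm{loc}}$.

The block $1_{\lambda D}K1_{\mu D}$ vanishes unless $\lambda^{-1}\mu$ lies in a fixed finite set $S\ni1$. Since $q_1\in L^2$ and $\E U(o)^2<\infty$, the rows $R_\lambda=1_{\lambda D}K$ satisfy $\E\|R_\lambda\|_{HS}^2<\infty$. To make them uniformly bounded, multiply by the injective block-diagonal operator $T=\bigoplus_\lambda(1+R_\lambda R_\lambda^*)^{-1/2}$. We get $T(\iota+K)=\iota+\widetilde K$, with $\widetilde K=(T-1)\iota+TK$. The rows of $\widetilde K$ have norm at most $2$ and Hilbert--Schmidt norm at most $2\|R_\lambda\|_{HS}$.

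Set $K_s=\sum_\lambda1_{\lambda D}\widetilde K1_{\lambda sD}$. Then $w_\pi^{-1}(\iota+\widetilde K)w_\pi=A^\pi$.
\end{proof}

We may now define
\[
d(\pi)=\Dim N(\pi),\qquad \kappa=d(\rho_0).
\]
By \eqref{e-rank}, $d(\pi)$ depends only on the isomorphism class of $\pi$, and not on the inner product. It is additive on direct sums. Since $\rho_0$ is the trivial representation, Theorem \ref{T-dos} says that $\kappa=0$.

For $0<\delta<1$, let $p_\delta$ be the spectral projection of $|A^\pi|$ for the interval $[0,\delta]$. On its range, the square summable operator $A^\pi-\iota\otimes I$ is bounded below by $1-\delta$. Therefore
\begin{equation}\label{e-pdelta}
\Tr p_\delta<\infty,\qquad \Tr p_\delta\downarrow d(\pi)\quad\text{as }\delta\downarrow0.
\end{equation}

\begin{Lemma}\label{L-dim}
\textup{(i)} If $\pi$ is unitary, then $d(\pi)=\kappa\dim\pi$.

\textup{(ii)} If $\pi'$ is a subrepresentation of $\pi$, then $d(\pi)\le d(\pi')+d(\pi/\pi')$.

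\textup{(iii)} If $\pi_j(\lambda)\to\pi(\lambda)$ for every $\lambda\in\Lambda$, then $\limsup d(\pi_j)\le d(\pi)$.
\end{Lemma}

\begin{proof}
(i) We have $N(\pi)=w_\pi^{-1}(N(\rho_0)\otimes F)$. Multiplication by $w_\pi$ is unitary and is the identity on $D$, so the two projections have the same trace over $D$.

(ii) The quotient map sends $N(\pi)$ into $N(\pi/\pi')$, with kernel $N(\pi')$. Apply \eqref{e-rank}.

(iii) As soon as $\|A^{\pi_j}-A^\pi\|<\delta$, the projection $p_\delta$ is injective on $N(\pi_j)$. Hence $d(\pi_j)\le\Tr p_\delta$, and we use \eqref{e-pdelta}.
\end{proof}

\subsection{The upper bound}

\begin{Prop}\label{P-up}
For every $m\ge0$,
\[
d(\rho_m)\le C\,|D|\,\bigl(1+\E U(o)^2\bigr)\log(m+2),
\]
where $C$ is the constant in \eqref{e-carl}.
\end{Prop}

\begin{proof}
Define a positive matrix $J(x)$ by $|J(x)\xi|=|w_{\rho_m}(x)\xi|_x$. It is $\Lambda$-periodic, and both $J$ and $J^{-1}$ are bounded. So $N'=JN(\rho_m)$ has dimension $d(\rho_m)$. Each $h\in N'_\omega$ corresponds to a solution $u$ with $|h(x)|=|u(x)|_x$. Let $P$ be the projection onto $N'$, and put
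\[
a=(1+U^2)^{1/2},\qquad N''=\{f\in L^2(\HH,F_m)\colon f/a\in N'\}.
\]

We first show that $\Dim N''=\Dim N'$. By \eqref{e-loc} and Bessel's inequality, an orthonormal basis $(h_j)$ of $N'_\omega$ satisfies
\[
\sum_j|h_j(x)|^2\le C_m\bigl(1+\|U\|_{L^2(B(x,1))}\bigr)^6.
\]
H\"older's inequality and the moment assumption then give $\E\|1_DaP\|_{HS}^2<\infty$. Apply the identity $\Tr T^*T=\Tr TT^*$ to $T=\min(a,R)P$ and let $R\to\infty$. This gives $\E\|aP1_D\|_{HS}^2<\infty$. Thus, almost surely, $ah\in L^2$ for every $h$ in the range of any $P1_{\lambda D}$. These ranges span a dense subspace of $N'$. Hence multiplication by $1/a$ maps $N''$ injectively onto a dense subspace of $N'$, and the dimensions agree by \eqref{e-rank}.

Now let $f=ah\in N''_\omega$. The corresponding solution satisfies
\[
\|u\|_{m,2}^2+\|(\Delta+1)u\|_{m,2}^2=\|f\|_2^2.
\]
By Corollary \ref{C-ext},
\[
|f(x)|^2\le C\,a(x)^2\,\frac{\log(m+2)}{m+1}\,\|f\|_2^2.
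\]
Let $(f_j)$ be an orthonormal basis of $N''_\omega$. Bessel's inequality, applied to each of the $m+1$ coordinates, gives $\sum_j|f_j(x)|^2\le Ca(x)^2\log(m+2)$. Integrate over $D$ and take the expectation.
\end{proof}

\subsection{The lower bound}

Let $\pi_t$, $t\in\C$, be representations of $\Lambda$ on $F$ such that each $\pi_t(\lambda)$ is a polynomial in $t$. Treating $t$ as a variable, we obtain a representation $\pi^{[n]}$ on $F[t]/(t^n)$.

\begin{Lemma}\label{L-jet}
\textup{(a)} If $d(\pi_t)\ge\alpha$ for $0<t<1$, then $d(\pi^{[n]})\ge n\alpha$ for all $n$.

\textup{(b)} If $d(\pi^{[n]})\ge n\alpha$ for all $n$, then $d(\pi_1)\ge\alpha$.
\end{Lemma}

\begin{proof}
(a) Let $Q$ be a monic polynomial of degree $n$. In the basis $1,t,\dots,t^{n-1}$, the representation on $F[t]/(Q)$ depends continuously on $Q$. If $Q$ has distinct roots $t_i\in(0,1)$, this representation is isomorphic to $\bigoplus_i\pi_{t_i}$. Let the roots tend to $0$ and use Lemma \ref{L-dim}~(iii).

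(b) Write $A(t)=A^{\pi_t}$, and suppose that $d(\pi_1)<\alpha$. By \eqref{e-pdelta}, the operator $|A(1)|$ has a spectral projection $p=p_\delta$ with $\beta=\Tr p<\alpha$. The bounded operator $L=(1-p)|A(1)|^{-2}A(1)^*$ satisfies $LA(1)=1-p$. Hence
\[
LA(t)+p=1-\sum_{j=1}^lB_j(1-t)^j
\]
for some $l\ge1$ and some square summable $B_j$.

The elements of $N(\pi^{[n]})$ are the polynomials $h=\sum_{i<n}h_it^i$ with $A(t)h\equiv0$ modulo $t^n$. By \eqref{e-rank}, those with $ph_i=0$ for all $i$ form a space $N_n$ with
\begin{equation}\label{e-Nn}
\Dim N_n\ge n(\alpha-\beta).
\end{equation}
For $h\in N_n$ we have $h\equiv\sum_jB_j(1-t)^jh$. Introduce the companion operator
\[
B(f_1,\dots,f_l)=\Bigl(\sum_jB_jf_j,\ f_1,\dots,f_{l-1}\Bigr),
\]
and reduce $v=(h,(1-t)h,\dots,(1-t)^{l-1}h)$ modulo $t^n$. Then $v\equiv(1-t)Bv$. In terms of the coefficients of $v$, this reads
\[
(B-1)v_i=Bv_{i-1},\qquad 0\le i<n,\quad v_{-1}=0.
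\]
By induction, $(B-1)^{i+1}v_i=0$. If $v_i=0$, then $v_{i-1}$ is killed both by $B$ and by $(B-1)^i$, so it vanishes. Thus $h\mapsto v_{n-1}$ maps $N_n$ injectively into $Z=\ker(B-1)^n$.

It remains to bound $\Dim Z$ independently of $n$. The operator $B$ is a square summable perturbation of a shift whose $l$-th power is zero, so $B^l$ is square summable. The space $Z$ is invariant under $B$, and $B^l=1+R$ on $Z$, with $R$ nilpotent. Since $1+R$ is invertible, the projection $e$ onto $Z$ has finite trace. The operator $R$ is strictly triangular with respect to the spaces $\ker R^i$, so its trace is zero. By the Cauchy--Schwarz inequality,
\[
\Tr e=\Tr(eB^le)\le(\Tr e)^{1/2}\bigl(\Tr (B^l)^*B^l\bigr)^{1/2}.
\]
Hence $\Dim N_n\le\Tr (B^l)^*B^l$ for all $n$, which contradicts \eqref{e-Nn}.
\end{proof}

\begin{Prop}\label{P-low}
If $\sigma$ is a representation of $W$ with $\sigma(-1)=-I$, then $d(\sigma|_\Lambda)\ge\kappa\dim\sigma$.
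\end{Prop}

\begin{proof}
\underline{Step 1.} We construct a deformation. Let $\mathbb S$ be the exterior algebra of $\C^{12}$. Let $c_i^*$ be exterior multiplication by the $i$-th basis vector, $c_i$ its adjoint, and $\gamma=(-1)^{\deg}$. Then $c_ic_j^*+c_j^*c_i=\delta_{ij}$ and $c_ic_j+c_jc_i=0$, while $\gamma$ anticommutes with all $c_i$ and $c_i^*$. In $\mathcal A[t]\otimes\operatorname{End}\mathbb S$ put
\begin{equation}\label{e-theta}
\theta_i=ts_i\otimes\gamma+(1-t^2)\otimes c_i+1\otimes c_i^*.
\end{equation}
We have $\theta_i^2=t^2+(1-t^2)=1$. For $i\sim j$,
\[
\theta_i\theta_j+\theta_j\theta_i=t^2(s_is_j+s_js_i)\otimes1=0.
\]
So the $\theta_i$ satisfy \eqref{e-rel}. Every $\mathcal A$-module $F$ thus gives a polynomial family $\pi_t^F$ of representations of $W$ on $F\otimes\mathbb S$.

Let $\mathcal A_j$ be the span of the words of length at most $j$ in the $s_i$. The $\theta_i$ have their coefficients in the graded subalgebra $\mathcal R=\bigoplus_jt^j\mathcal A_j$ of $\mathcal A[t]$. Let $\mathcal R_n$ be the finite-dimensional quotient of $\mathcal R$ by the terms of degree at least $n$. For every $\mathcal R_n$-module $Y$, formula \eqref{e-theta} defines a representation $\Theta(Y)$ of $\Lambda$ on $Y\otimes\mathbb S$. This construction respects submodules, quotients and direct sums, and
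\[
\Theta\bigl(F[t]/(t^n)\bigr)=(\pi^F)^{[n]}.
\]

\smallbreak
\underline{Step 2.} The elements of positive degree span a nilpotent ideal of $\mathcal R_n$. Hence every composition factor of $Y$ is one dimensional, with $t$ and all $ts_i$ acting as zero. On such a factor $\theta_i$ acts as $c_i+c_i^*$, which is unitary. By Lemma \ref{L-dim}~(i) and (ii),
\begin{equation}\label{e-full}
d(\Theta(Y))\le2^{12}\kappa\dim Y.
\end{equation}
Call $Y$ \textit{full} if equality holds. Direct sums of full modules are full. If $Y$ is full and $Y'$ is a submodule, then
\[
2^{12}\kappa\dim Y\le d(\Theta(Y'))+d(\Theta(Y/Y')).
\]
Since $\kappa<\infty$, inequality \eqref{e-full} forces both $Y'$ and $Y/Y'$ to be full.

\smallbreak
\underline{Step 3.} We show that every $\mathcal R_n$-module is full. The group $W\subset GL_4(\R)$ is finitely generated, so it is residually finite by Malcev's theorem. Choose a finite quotient $\overline W$ into which the finite set $\{\pm w\colon w\text{ a word of length}<n\}$ injects. Let $F_0$ be the subspace of $\ell^2(\overline W)$ on which $-1$ acts as $-I$. This is a unitary representation of $W$, and no nonzero element of $\mathcal A_{n-1}$ kills the vector $\delta_1-\delta_{-1}$. Therefore $Y_0=F_0[t]/(t^n)$ is a faithful $\mathcal R_n$-module.

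Let $0<t<1$ and $r=\sqrt{1-t^2}$. Conjugation by $1\otimes r^{\deg}$ turns $\theta_i$ into
\[
ts_i\otimes\gamma+r\otimes(c_i+c_i^*).
\]
On $F_0\otimes\mathbb S$ this is a self-adjoint involution, and hence unitary. By Lemmas \ref{L-dim}~(i) and \ref{L-jet}~(a), the module $Y_0$ is full.

If $y_1,\dots,y_q$ is a basis of $Y_0$, then $b\mapsto(by_1,\dots,by_q)$ embeds $\mathcal R_n$ in $Y_0^q$. So $\mathcal R_n$ is full. Every module is a quotient of a direct sum of copies of $\mathcal R_n$, and is therefore full as well.

\smallbreak
\underline{Step 4.} Let $F$ be the space of $\sigma$. By Step 3, $F[t]/(t^n)$ is full for every $n$. Lemma \ref{L-jet}~(b) gives
\[
d(\pi_1^F)\ge2^{12}\kappa\dim\sigma.
\]
At $t=1$ we have $\theta_i=s_i\otimes\gamma+1\otimes c_i^*$. This operator preserves the decreasing filtration by exterior degree, and acts on the successive quotients as $s_i\otimes\gamma$. The elements of $\Lambda$ are, up to sign, words of even length in the $s_i$. So the successive quotients add up to $2^{12}$ copies of $\sigma|_\Lambda$. By Lemma \ref{L-dim}~(ii), $d(\pi_1^F)\le2^{12}d(\sigma|_\Lambda)$, and the proposition follows.
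\end{proof}

\subsection{Proof of Theorem \ref{T-dos}}

Let $m$ be odd, so that $\rho_m(-1)=-I$. Let $\sigma$ be the representation of $G^\pm$ induced from $\rho_m$. Then $\sigma(-1)=-I$ and $\sigma|_G=\rho_m\oplus\overline{\rho_m}$. Since $U$ is real, complex conjugation shows that $d(\overline{\rho_m})=d(\rho_m)$. Propositions \ref{P-low} and \ref{P-up} give
\[
(m+1)\kappa\le d(\rho_m)\le C\,|D|\,\bigl(1+\E U(o)^2\bigr)\log(m+2).
\]
Letting $m\to\infty$, we find $\kappa=0$. The trace is faithful, so almost surely there is no nonzero $L^2$ solution. Eigenfunctions of $H_\omega$ are such solutions, and hence $\nu(\{E\})=0$. \qed

\section{Bounded potentials and closed manifolds}

Let $\mathcal V$ be the set of real $V\in L^\infty(\HH)$ with $\|V\|_\infty\le M$, in the weak-$*$ topology. It is compact and metrizable, and $G$ acts on it by homeomorphisms. So the invariant probability measures $\mu$ on $\mathcal V$ form a weakly compact set.

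Each such $\mu$ defines a stationary potential, if we take as the value $V(x)$ the upper limit of the averages over $B(x,1/j)$. Its density of states $\nu_\mu$ has no atoms, by Theorem \ref{T-dos}. Conversely, the density of states of a stationary potential bounded by $M$ is $\nu_\mu$, where $\mu$ is its law.

We shall use the free heat kernel
\begin{equation}\label{e-heat}
p_t(x,y)=(4\pi t)^{-3/2}\,\frac{s}{\sinh s}\,e^{-t-s^2/4t},\qquad s=\dist(x,y).
\end{equation}

\begin{Lemma}\label{L-cont}
If $\mu_j\to\mu$ weakly, then $\int e^{-tE}d\nu_{\mu_j}(E)\to\int e^{-tE}d\nu_\mu(E)$ for every $t>0$.
\end{Lemma}

\begin{proof}
It suffices to check that $V\mapsto\tr(1_De^{t(\Delta-V)}1_D)$ is continuous on $\mathcal V$. The $n$-th term of its Dyson series has the form
\[
(-1)^n\int V(x_1)\cdots V(x_n)\,k_n(x_1,\dots,x_n)\,dx_1\cdots dx_n.
\]
Here $k_n\ge0$ does not depend on $V$, and $\int k_n=|D|\,p_t(o,o)\,t^n/n!$ by the semigroup property. Each term is weak-$*$ continuous on $\mathcal V$, because finite sums of product functions are dense in $L^1$. The series converges uniformly.
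\end{proof}

Suppose that $\nu_j$ are positive measures on $[-M,\infty)$ whose Laplace transforms converge to that of $\nu_\mu$. Then $\nu_j\to\nu_\mu$ vaguely \cite[Section XIII.1]{Fe}. If intervals $I_j$ shrink to a point $E$, it follows that
\begin{equation}\label{e-shrink}
\limsup_{j\to\infty}\nu_j(I_j)\le\inf_{\delta>0}\nu_\mu([E-\delta,E+\delta])=\nu_\mu(\{E\})=0.
\end{equation}

\begin{proof}[Proof of Corollary \ref{C-unif}]
If the statement fails, there are invariant measures $\mu_j$ and numbers $|E_j|\le M$ with $\nu_{\mu_j}([E_j,E_j+1/j])>\eta$. Pass to a subsequence along which $\mu_j$ and $E_j$ converge. Lemma \ref{L-cont} and \eqref{e-shrink} give a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-mult}]
Let $M=\sup_j\|V_j\|_\infty$, and let $\nu_j$ be the eigenvalue counting measure of $-\Delta+V_j$, divided by $\vol X_j$. Write $X_j=\Gamma_j\backslash\HH$ with $\Gamma_j\subset PSL_2(\C)$, and lift $V_j$ to $\widetilde V_j\in\mathcal V$. Let $\mu_j$ be the law of $x\mapsto\widetilde V_j(gx)$, where $g$ is Haar distributed in $\Gamma_j\backslash PSL_2(\C)$. This law is invariant. It suffices to show that $\nu_j(I_j)\to0$ along any subsequence for which $\mu_j$ converges to some $\mu$ and $I_j$ shrinks to a point.

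The kernel $k_{t,j}$ of $e^{t(\Delta-\widetilde V_j)}$ satisfies $0\le k_{t,j}\le e^{tM}p_t$, and
\[
\int e^{-tE}d\nu_j(E)=\frac1{\vol X_j}\int_{X_j}\sum_{\gamma\in\Gamma_j}k_{t,j}(x,\gamma x)\,dx.
\]
The term $\gamma=1$ contributes $\int e^{-tE}d\nu_{\mu_j}(E)$. The orbits of the groups $\Gamma_j$ are uniformly separated. By \eqref{e-heat}, the sum $\sum_{\gamma\ne1}p_t(x,\gamma x)$ is therefore bounded uniformly in $j$ and $x$. It also tends to $0$, uniformly, as the injectivity radius at $x$ tends to infinity. Since $X_j$ converges to $\HH$, the terms with $\gamma\ne1$ contribute $o(1)$.

By Lemma \ref{L-cont}, the Laplace transforms of $\nu_j$ converge to that of $\nu_\mu$. Now \eqref{e-shrink} gives $\nu_j(I_j)\to0$.
\end{proof}

\end{document}
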